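\documentclass[12pt,headings=big]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{hypo}[theo]{Standing assumption}
\newtheorem{theomain}{Theorem}
\renewcommand{\thetheomain}{\Alph{theomain}}
\newtheorem*{nota}{Notation}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\cA}{\mathscr{A}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Analytic perturbation theory for\\ quantum spin systems with a stable gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
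\maketitle

\begin{abstract}
We prove that if the spectral gap of a finite-range quantum spin system
survives small self-adjoint perturbations with polynomial decay, then it also
survives small \emph{complex} local perturbations, with a radius independent of
the volume. Consequently the Rayleigh--Schr\"odinger series converge, and the
ground state energy density is real analytic in the interior of a gapped phase,
in every dimension. The unperturbed model need not be classical, commuting or
frustration-free. The results cover in particular the frustration-free models
with local gap and local topological order, for which in general only
smoothness was known.
\end{abstract}

\section{Introduction}

\paragraph{General framework}
Let $H=\sum_x h_x$ be the Hamiltonian of a quantum spin system, with a ground
state separated from the rest of the spectrum by a gap $\gamma$, and let $V$ be
a sum of local terms spread over a region $\Lambda$. The lowest eigenvalue of
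$H+zV$ is analytic for $|z|<\gamma/(2\|V\|)$ \cite{Kato}, but this radius is of
order $1/|\Lambda|$ and says nothing in the thermodynamic limit. In physics one
nevertheless takes for granted that the ground state energy density is analytic
inside a gapped phase; a quantum phase transition is even defined as a point
where it is not \cite{Sachdev}. The problem we address is to prove this
analyticity. It leads one to ask for a spectral gap of the non-self-adjoint
operator $H+zV$, for $z$ in a complex disc which does not shrink as $\Lambda$
grows.

\paragraph{A word on stability}
A gap at one value of the parameter cannot be enough, since it may be present
at a first order transition (Section \ref{sec:Ising}). A phase should be an open
set, so we shall assume that the gap is \emph{stable}: it does not close under
small self-adjoint perturbations with polynomial decay. The question is then
whether real stability implies complex stability.

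\paragraph{Previous works (1): expansions around solvable models}
When $H$ is a sum of one-site terms, or is classical with a Peierls condition,
convergent expansions are available \cite{KT,DFF,BKU,BDL}. Yarotsky
\cite{Yarotsky} extended them to relatively bounded perturbations and reached
the AKLT chain, and Klich \cite{Klich} applied them to commuting topologically
ordered models. Del Vecchio, Fr\"ohlich, Pizzo and Rossi \cite{DFPR} proved
analyticity by block-diagonalization for perturbations of non-interacting
chains. The closest work to ours is by De Roeck and Sch\"utz \cite{DS17}. They
raise the problem of extending the theory of gapped phases to non-self-adjoint
perturbations, and solve it for non-interacting spins by a KAM scheme. All these
results need $H$ to be, possibly after blocking, close to a commuting model.

\paragraph{Previous works (2): quasi-adiabatic continuation}
Far from commuting models, the main tool is the spectral flow
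\cite{HW,BMNS,MO}. Following Bravyi, Hastings and Michalakis \cite{BHM},
Michalakis and Zwolak \cite{MZ} used it to prove stability of the gap for
frustration-free models with a local gap and local topological order; the
infinite-volume version is due to Nachtergaele, Sims and Young \cite{NSY}.
This method gives smooth dependence on the parameters, but is confined to real
ones. It spreads each local term over balls of radius $r$ with amplitude at best
$e^{-cr}$, while a non-unitary conjugation of strength $\varepsilon$ per site
can multiply an operator on such a ball by $e^{\varepsilon r^d}$.

\paragraph{Previous works (3): effective perturbation theory}
Kloeckner \cite{Klo1,Klo2} controls the leading eigenvalue of a perturbed Markov
operator in a complex ball whose radius depends on the gap alone. He works in a
Banach algebra, where exponentials of the perturbation have explicit Taylor
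remainders, and exploits the freedom to choose a norm in which the unperturbed
problem is a contraction. We take up the aim of such a uniform complex radius. For classical spin
systems, analyticity has been deduced from several hypotheses on real parameters
only, see \cite{DS87,Ott} and recently \cite{DG,SS}; these works are concerned
with Gibbs measures rather than ground states.

\paragraph{Contributions of this work}
Assuming a stable gap, on any graph of polynomial growth, we obtain:
\begin{itemize}
\item a gap under complex perturbations, with a radius depending only on the
constants in the assumptions (Theorem \ref{theo:A});
\item geometric bounds on the Rayleigh--Schr\"odinger coefficients, and
uniform bounds on local expectations (Theorem \ref{theo:B});
\item on $\mathbb{Z}^d$, analyticity of the ground state energy density
(Theorem \ref{theo:C}).
\end{itemize}
To our knowledge these statements are new already under the hypotheses of
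\cite{MZ,NSY}.

Instead of choosing one norm, we choose a new one at each step of an iteration.
At scale $\ell$ a set is measured by the number of balls of radius $\ell$ needed
to cover it. By the time such balls appear as supports, the conjugations which
remain to be done have strength a large negative power of $\ell$, and the loss
described above does not occur. Several ingredients are borrowed. Iterated
conjugation leaving a relatively bounded remainder comes from \cite{BHM,DS17},
and was used around a general gapped Hamiltonian, for finitely many steps, by
Yin and Lucas \cite{YL}. Time averages which make local terms preserve the
ground state come from \cite{HW,Kitaev}. Treating small and large sets
separately under a change of scale is standard in the renormalization group
\cite{BY}. The two further tools we need are a seminorm in which the linearized
step contracts (Lemma \ref{lemm:nu}) and creation operators of small norm
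(Lemma \ref{lemm:creation}).

\paragraph{Structure of the article}
Section \ref{sec:results} contains the assumptions and statements, and Section
\ref{sec:examples} shows when the assumptions hold. Section
\ref{sec:perturbation} sets up the norms. The iteration step is proved in
Section \ref{sec:main}. We deduce Theorems \ref{theo:A} and \ref{theo:B} in
Section \ref{sec:gap}, and Theorem \ref{theo:C} in Section \ref{sec:limit}.

\section{Assumptions and main results}\label{sec:results}

Let $\Gamma$ be a connected graph, finite or infinite, whose closed balls
satisfy $|B(x,r)|\le\kappa r^d$ for all $r\ge1$, where $d\ge1$. All radii will
be positive integers. Each site carries a finite-dimensional Hilbert space. For
a finite set $X$ we write $\cA_X$ for the algebra of operators acting on the
sites of $X$. Such operators are called local, and $\cA$ is their norm closure.

\begin{nota}
We denote by $\Pi_{x,R}:\cA\to\cA_{B(x,R)}$ the normalized partial trace, a
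positive projection of norm $1$. Given an exponent $q\ge1$, we set
\[\tail_{x,R}(Y)=\|Y-\Pi_{x,R}Y\|,\qquad
|Y|_x=\|Y\|+\sup_{R\ge1}R^q\tail_{x,R}(Y).\]
\end{nota}
Note that $\tail_{x,R}(Y)\le2\|Y-Y'\|$ for every $Y'\in\cA_{B(x,R)}$.

\subsection{Assumptions}

Fix self-adjoint terms $h_x\in\cA_{B(x,\rho)}$ with $\|h_x\|\le1$. They generate
a dynamics $\tau_t$ on $\cA$. Let $\omega$ be a ground state, and let $\cA$ act
on its GNS Hilbert space, with cyclic vector $\Omega$. There is a self-adjoint
$H\ge0$ such that $H\Omega=0$ and $\tau_t(O)=e^{itH}Oe^{-itH}$. Local operators
$O$ preserve the domain of $H$, satisfy $[H,O]=\sum_x[h_x,O]$, and the vectors
$O\Omega$ form a core \cite{BR}. Let $Q$ be the orthogonal projection on
$\Omega^\perp$.

\begin{hypo}\label{hypo:gap}
There is $\gamma>0$ such that $H\ge\gamma Q$.
\end{hypo}

When $\Gamma$ is finite and the ground state is unique, $H$ is just $\sum h_x$
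minus its lowest eigenvalue. When $\Gamma$ is infinite, the assumption is a
bulk gap, which allows for edge modes and topological order.

\begin{hypo}\label{hypo:stable}
There are $q,\Theta\ge1$ such that for every finite family $(Y_x)$ of
self-adjoint elements of $\cA$ with $|Y_x|_x\le1$ and $Y_x\Omega=0$,
\[\sum_xY_x\le\Theta H .\]
\end{hypo}

\begin{rema}
This inequality is the only consequence of stability that we use. It holds
whenever the gap is stable (Proposition \ref{prop:stable}), and it can be
checked directly for frustration-free models (Proposition \ref{prop:FF}).
\end{rema}

We call $\kappa,d,\rho,\gamma,q,\Theta$ the \emph{data}. The letter $C$ denotes
constants which depend only on the data, unless otherwise stated.

An \emph{interaction} is a family $V=(V_X)$ indexed by the non-empty finite
connected subsets of $\Gamma$, with $V_X\in\cA_X$ not necessarily self-adjoint.
It is \emph{finite} if only finitely many terms are non-zero, and we then write
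$\widehat V=\sum_XV_X$. We set
\[\|V\|_*=\sup_{y\in\Gamma}\sum_{X\ni y}e^{|X|}\|V_X\|.\]
This norm measures the strength per site, and does not grow with the size of the
perturbed region.

\subsection{Complex stability of the gap}

\begin{theomain}\label{theo:A}
There is $\varepsilon_0>0$, depending only on the data, with the following
property. For every finite interaction $V$ with $\|V\|_*<\varepsilon_0$, the
operator $H+\widehat V$ has an algebraically simple eigenvalue $E(V)$, and the
rest of its spectrum lies in
\[\{z\in\mathbb{C}:\ \re z\ge\re E(V)+\gamma/2\}.\]
\end{theomain}

Let $P_V$ be the corresponding spectral projection and put
$\omega_V(O)=\tr(P_VO)$. For self-adjoint $\widehat V$, this is the perturbed
ground state.

\begin{theomain}\label{theo:B}
The functions $E(V)$ and $\omega_V(O)$ are holomorphic on the ball
$\|V\|_*<\varepsilon_0$ of any finite-dimensional space of finite interactions.
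The coefficients of the series $E(zV)=\sum_{n\ge1}E_nz^n$ satisfy
\[|E_n|\le2\|\widehat V\|\,\big(\|V\|_*/\varepsilon_0\big)^{n-1}.\]
Moreover $|\omega_V(O)|\le2e^{|X|}\|O\|$ on this ball, whenever $X$ is connected
and $O\in\cA_X$.
\end{theomain}

The radius $\varepsilon_0$ can be computed from the proof. It is very small, and
we make no attempt to evaluate it.

\subsection{The ground state energy density}

Take $\Gamma=\mathbb{Z}^d$ with identical sites. Let
$z\mapsto h_0(z)\in\cA_{B(0,\rho)}$ be holomorphic near $0\in\mathbb{C}^n$ and
self-adjoint for real $z$, with $\|h_0(0)\|\le1$, and let $h_x(z)$ be its
translates. For a cube $\Lambda$ put
$H_\Lambda(z)=\sum_{B(x,\rho)\subset\Lambda}h_x(z)$. For real $z$, the ground
state energy density is
\[e(z)=\lim_{\Lambda\uparrow\mathbb{Z}^d}
\frac{\min\operatorname{spec}H_\Lambda(z)}{|\Lambda|};\]
the limit exists by the usual decomposition of a cube into smaller ones.

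\begin{theomain}\label{theo:C}
Assume one of the following.
\begin{enumerate}
\item[\textup{(i)}] The terms $h_x(0)$ have a ground state $\omega$ satisfying
Assumptions \ref{hypo:gap} and \ref{hypo:stable}.
\item[\textup{(ii)}] There are $\gamma,\varepsilon_*>0$ and $q\ge1$ such that on
every large enough torus $(\mathbb{Z}/L\mathbb{Z})^d$, the lowest eigenvalue of
$\sum_xh_x(0)$ is simple with gap at least $\gamma$, and the lowest eigenvalue
of $\sum_x(h_x(0)+Y_x)$ is simple whenever the $Y_x$ are the translates of a
self-adjoint $Y_0$ with $|Y_0|_0\le\varepsilon_*$.
\end{enumerate}
Then $e$ is real analytic near $0$. In case \textup{(i)} there are also, for real
$z$ near $0$, ground states $\omega_z$ of the terms $h_x(z)$ such that
$\omega_0=\omega$ and $z\mapsto\omega_z(O)$ is real analytic for every local $O$.
\end{theomain}

In particular, along an analytic path of finite-range interactions, $e$ is
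analytic at every point lying in the interior of a gapped phase in the sense of
(ii).

\begin{rema}
The interior is taken among perturbations with polynomial decay, for an exponent
$q$ as large as one wishes. We do not know whether a uniform gap along the path
alone implies analyticity.
\end{rema}

\section{Examples}\label{sec:examples}

\subsection{Stable gaps}

\begin{prop}\label{prop:stable}
Suppose that there is $\varepsilon_*\in(0,1]$ such that, for every finite
self-adjoint family with $|Y_x|_x\le\varepsilon_*$, the bottom of the spectrum
of $H+\sum Y_x$ is a simple isolated eigenvalue. Then Assumption
\ref{hypo:stable} holds with $\Theta=1/\varepsilon_*$.
\end{prop}

\begin{proof}
Let $Y=\sum Y_x$ be as in Assumption \ref{hypo:stable}, so that $Y=QYQ$. Let $t$
be the largest number in $[0,\varepsilon_*]$ such that $H-tY\ge0$. The vector
$\Omega$ is in the kernel of $H-tY$, so by hypothesis $H-tY\ge\gamma'Q$ for some
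$\gamma'>0$. As $Y$ is bounded, $H-t'Y\ge0$ for $t'$ slightly larger than $t$.
Hence $t=\varepsilon_*$.
\end{proof}

\subsection{Frustration-free models}

Suppose that $h_x\ge0$ and $h_x\Omega=0$ for all $x$. Let $H_{x,r}$ be the sum of
the $h_y$ with $B(y,\rho)\subset B(x,r)$, and let $P_{x,r}$ be the projection on
its kernel. The conditions below are the local gap and local topological order
conditions of \cite{MZ,NSY}, in a form where polynomial rates suffice.
Conditions of this kind hold for the toric code \cite{BHM}, and for
non-commuting models such as decorated AKLT models in two dimensions \cite{LMY}.

\begin{prop}\label{prop:FF}
Suppose there are $s\ge0$ and $C_1$ such that, with $q=s+d+1$, for all $x$, $r$
and $O\in\cA_{B(x,r)}$,
\[1-P_{x,r}\le C_1r^sH_{x,r},\qquad
\|P_{x,2r}(O-\omega(O))P_{x,2r}\|\le C_1r^{-2q}\|O\|.\]
Then Assumption \ref{hypo:stable} holds.
\end{prop}

\begin{proof}
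We use the telescoping argument of \cite{BHM,MZ}; here $C$ depends on
$C_1,s,d,\kappa$. Let $Y=Y^*$ satisfy $|Y|_x\le1$ and $Y\Omega=0$. For $n\ge0$ set
\[Y^n=\Pi_{x,2^n}Y,\qquad P^n=P_{x,2^{n+1}},\qquad Z^n=(1-P^n)Y^n(1-P^n),\]
and $Z^{-1}=0$. We have $\|Y^n\Omega\|\le\|Y^n-Y\|\le2^{-nq}$. The second
condition applied to the square of $Y^n$ then gives $\|Y^nP^n\|\le C2^{-nq}$,
whence $\|Z^n-Y\|\le C2^{-nq}$. The self-adjoint operator $Z^n-Z^{n-1}$ has norm
at most $C2^{-nq}$ and vanishes on the range of $P^n$. Therefore
\[Y\le C\sum_{n\ge0}2^{-nq}(1-P^n)\le C\sum_{n\ge0}2^{n(s-q)}H_{x,2^{n+1}}.\]
For local $O$ we have
$\langle O\Omega,HO\Omega\rangle=\sum_y\langle O\Omega,h_yO\Omega\rangle$, so any
finite sum over $x$ of the $H_{x,r}$ is at most $\kappa r^dH$. Summing the last
display over $x$ gives a convergent series, because $q>s+d$.
\end{proof}

\subsection{A gap is not enough}\label{sec:Ising}

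Consider the classical ferromagnet $\sum_{x\sim y}(1-\sigma^3_x\sigma^3_y)$ on
$\mathbb{Z}^d$, in the state with all spins up. Flipping a finite set costs twice
its number of boundary edges, so Assumption \ref{hypo:gap} holds. Assumption
\ref{hypo:stable} fails, as one sees by testing $Y_x=1-\sigma^3_x$ on a large
flipped cube. The conclusion of Theorem \ref{theo:C} fails too: adding the field
$z\sum_x\sigma_x^3$ gives $e(z)=-|z|$.

\section{Connection with perturbation theory}\label{sec:perturbation}

Suppose that $H+\widehat V$ is similar to $H+c+Y+Z$, where $c$ is a scalar, $Y$
and $Y^*$ annihilate $\Omega$, $Y$ is small relative to $H$, and $Z$ is small in
operator norm. Ordinary perturbation theory then gives Theorem \ref{theo:A}. We
shall reach this form by successive conjugations, and this section collects what
is needed to control them.

\subsection{Locality of the dynamics}

\begin{theo}[Lieb--Robinson bound \cite{LR,NS}]\label{theo:LR}
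There are $C,v,\mu>0$, depending only on $\kappa,d,\rho$, such that for all
$O\in\cA_X$ and $O'\in\cA_{X'}$,
\[\|[\tau_t(O),O']\|\le C|X|\,\|O\|\,\|O'\|\,e^{v|t|-\mu\dist(X,X')}.\]
\end{theo}

\begin{lemm}\label{lemm:local}
Let $k>d$ and $O\in\cA_{B(x,r)}$. Constants may depend on $k$, and in
\textup{(a)} on $u$.
\begin{enumerate}
\item[\textup{(a)}] If $\int(1+|t|)^k|u(t)|\dd t<\infty$, then for $R\ge2r$,
\[\tail_{x,R}\Big(\int u(t)\tau_t(O)\dd t\Big)\le C\|O\|R^{-k}.\]
\item[\textup{(b)}] We have $[H,O]\in\cA_{B(x,r+2\rho)}$ and
$\|[H,O]\|\le Cr^d\|O\|$.
\item[\textup{(c)}] If $\tail_{x,R}(Y)\le MR^{-k}$ for all $R\ge r$, then $Y$
preserves the domain of $H$, $[H,Y]\in\cA$, and
$\|[H,Y-\Pi_{x,R}Y]\|\le CMR^{d-k}$ for $R\ge r$.
\end{enumerate}
\end{lemm}

\begin{proof}
The partial trace is a limit of averages of conjugations by unitaries supported
outside $B(x,R)$. Theorem \ref{theo:LR} thus gives
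$\tail_{x,R}(\tau_t(O))\le CR^d\|O\|e^{v|t|-\mu R/2}$. Using this for
$|t|\le\mu R/(4v)$, and the bound $2\|O\|$ otherwise, yields (a). For (b), count
the $h_y$ whose support meets $B(x,r)$. For (c), apply (b) to each term of
\[Y-\Pi_{x,R}Y=\sum_{n\ge0}(\Pi_{x,2^{n+1}R}-\Pi_{x,2^nR})Y\]
and use that $H$ is closed.
\end{proof}

\subsection{A scale of norms}

Let $|X|_\ell$ be the least number of balls of radius $\ell$ needed to cover $X$.
It is subadditive in $X$ and non-increasing in $\ell$. For an interaction $W$ we
set
\[\|W\|_{\ell,a}=\sup_{y\in\Gamma}\sum_{X\ni y}e^{a|X|_\ell}\|W_X\|,\]
so that $\|W\|_{\ell,1}\le\|W\|_*$.

\begin{lemm}\label{lemm:cover}
If $X$ is connected and $x\in X$, then $X\subset B(x,3\ell|X|_\ell)$. For every
integer $K\ge16$ we have $|X|_{K\ell}\le1+\frac12|X|_\ell$, and therefore
$\|W\|_{K\ell,2}\le e^2\|W\|_{\ell,1}$.
\end{lemm}

\begin{proof}
If $X$ contains a point at distance $t$ from $x$, it contains points at all
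smaller distances. Points at distances $0,3\ell,6\ell,\dots$ from $x$ cannot
share a ball of radius $\ell$, so $|X|_\ell>t/(3\ell)$.

Now take a maximal subset of $X$ with mutual distances greater than $K\ell$, and
let $N$ be its cardinality. Then $|X|_{K\ell}\le N$. If $N\ge2$, choose around
each of these $N$ centers one point of $X$ at each distance
$3i\ell\le K\ell/2-\ell$, $i\ge0$. This gives at least $K/8$ points per center,
and all the chosen points are more than $2\ell$ apart. Hence
$N\le8|X|_\ell/K\le\frac12|X|_\ell$.
\end{proof}

Let $A=\sum_xA_x$ be a finite sum with $A_x\in\cA_{B(x,\ell)}$. We denote by
$\ad W$ the interaction obtained by attaching $[W_X,A_x]$ to the set
$X\cup B(x,\ell)$, for all $X$ and $x$ such that $B(x,\ell)$ meets $X$. The sum
of its terms is $[\widehat W,A]$. Thus $e^{-A}\widehat We^A$ is the sum of the
terms of $\sum_{n\ge0}\ad^nW/n!$. The same expansion holds for $e^{-A}He^A$, the
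term $n=0$ being $H$, since $A$ commutes with all but finitely many $h_y$. The
next estimate is of a familiar kind, compare \cite{ADHH}.

\begin{lemm}\label{lemm:conj}
If $\|A_x\|\le\alpha$ for all $x$, then
$\|\ad^nW\|_{\ell,1}\le n!\,(C\ell^{2d}\alpha)^n\|W\|_{\ell,2}$ for all $n\ge1$.
\end{lemm}

\begin{proof}
Let $1\le a'<a\le2$ and fix a site $y$. A term of $\ad W$ whose set contains $y$
has $y\in X$ or $y\in B(x,\ell)$. For given $X$, at most
$\kappa(2\ell)^d|X|_\ell$ balls $B(x,\ell)$ meet $X$. At most $\kappa\ell^d$
balls contain $y$, and each has at most $\kappa\ell^d$ sites. Using
$|X\cup B(x,\ell)|_\ell\le|X|_\ell+1$ and $te^{a't}\le e^{at}/(a-a')$, we get
\[\|\ad W\|_{\ell,a'}\le2e^2\alpha
\Big(\frac{\kappa(2\ell)^d}{a-a'}+\kappa^2\ell^{2d}\Big)\|W\|_{\ell,a}
\le\frac{C\ell^{2d}\alpha}{a-a'}\|W\|_{\ell,a}.\]
Apply this $n$ times with $a-a'=1/n$, and use $n^n\le e^nn!$.
\end{proof}

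\section{Main estimates}\label{sec:main}

Let $G$ be the bounded operator equal to $H^{-1/2}$ on $\Omega^\perp$ and to $0$
on $\Omega$. We measure how far an operator is from preserving the ground state
by the seminorm
\[\nu(O)=\max\{\|GO\Omega\|,\|GO^*\Omega\|\}\le\gamma^{-1/2}\|O\|.\]
We say that $Y$ is \emph{silent} if $Y\Omega=Y^*\Omega=0$, that is, if $Y=QYQ$.

\begin{lemm}\label{lemm:nu}
\textup{(a)} If $O\in\cA_{B(x,r)}$, then $\|QO\Omega\|^2\le Cr^d\nu(O)\|O\|$.

\textup{(b)} Let $Y=\sum Y_x$ be a finite sum of silent operators with
$|Y_x|_x\le\beta$. Then $\|GYG\|\le2\Theta\beta$, and for every local $A$,
\[\nu([Y,A])\le2\Theta\beta\,\nu([H,A]).\]
\end{lemm}

\begin{proof}
For local $O$ we have $QO\Omega=G^2[H,O]\Omega$. Hence
$\|QO\Omega\|^2=\langle GO\Omega,G[H,O]\Omega\rangle$, and (a) follows from
Lemma \ref{lemm:local}(b).

Assumption \ref{hypo:stable}, applied to the real and imaginary parts of the
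$\pm Y_x/\beta$, gives $\|GYG\|\le2\Theta\beta$. Since $Y$ is silent,
\[G[Y,A]\Omega=GYQA\Omega=(GYG)\,G[H,A]\Omega.\]
The same identity for $Y^*$ and $A^*$ completes the proof of (b).
\end{proof}

Part (b) is the contraction which drives the iteration: its constant does not
depend on the size of the support of $A$. However $\nu$ only sees the action on
$\Omega$, whereas Lemma \ref{lemm:conj} needs operator norms. The next lemma
passes from one to the other.

\begin{lemm}\label{lemm:creation}
Fix an integer $k>d$, on which constants may depend. Let $O\in\cA_{B(x,r)}$ and
let $\eta>0$ satisfy $\|O\Omega\|\le\eta$. There is $a\in\cA$ such that
\[a\Omega=G^2O\Omega,\qquad a^*\Omega=0,\qquad\|a\|\le C\eta,\]
\[\tail_{x,R}(a)\le C\|O\|\big(1+\|O\|^2/\eta^2\big)R^{-k}\qquad(R\ge2r).\]
\end{lemm}

\begin{proof}
Write $\hat u(s)=\int u(t)e^{its}\dd t$. Choose $w$ such that $\hat w$ is smooth,
vanishes for $s\le\gamma/2$, and equals $1/s$ for $s\ge\gamma$. The function
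$\hat w$ and all its derivatives are square integrable. Hence
$\int(1+t^2)^j|w|^2\dd t<\infty$ for every $j$, and $w$ has finite absolute
moments of all orders.

Let $f$ be the convolution of $(1+t^2)^{-k}$ with $|\psi|^2$, where
$\hat\psi\ne0$ is smooth and compactly supported in $(-\gamma/2,\gamma/2)$,
normalized so that $\int f=1$. Then $\hat f$ vanishes outside $(-\gamma,\gamma)$,
and $f$ lies between two positive multiples of $(1+t^2)^{-k}$. Set
\[a_0=\int w(t)\tau_t(O)\dd t,\qquad N=\int f(t)\tau_t(O^*O)\dd t\ \ge0.\]
By Assumption \ref{hypo:gap} and the spectral theorem,
\[a_0\Omega=\hat w(H)O\Omega=G^2O\Omega,\qquad
a_0^*\Omega=\hat w(-H)^*O^*\Omega=0,\]
\[N\Omega=\hat f(H)O^*O\Omega=\|O\Omega\|^2\Omega.\]
For any vector $\phi$, the Cauchy--Schwarz inequality gives
\[\|a_0\phi\|^2\le\int\frac{|w|^2}{f}\dd t\int f(t)\|\tau_t(O)\phi\|^2\dd t,\]
that is, $a_0^*a_0\le CN$. We now damp $a_0$ where $N$ is large, by setting
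\[\chi=(\eta^2+\|O\Omega\|^2)(\eta^2+N)^{-1},\qquad a=a_0\chi.\]
Since $\chi=\chi^*$ and $\chi\Omega=\Omega$, the two identities in the statement
hold. Moreover
\[\|a\|^2\le C\|\chi N\chi\|\le
C\sup_{s\ge0}\frac{4\eta^4s}{(\eta^2+s)^2}=C\eta^2.\]

Finally let $\chi'\in\cA_{B(x,R)}$ be defined like $\chi$, with
$\Pi_{x,R}N\ge0$ in place of $N$. Then $\|\chi'\|\le2$, and
$\|\chi-\chi'\|\le2\eta^{-2}\tail_{x,R}(N)$ by the resolvent identity. Therefore
\[\|a-(\Pi_{x,R}a_0)\chi'\|\le
2\eta^{-2}\|a_0\|\tail_{x,R}(N)+2\tail_{x,R}(a_0),\]
and Lemma \ref{lemm:local}(a) concludes.
\end{proof}

We now fix the parameters of the iteration. Let $p=\lceil q\rceil+13\lceil
d\rceil+2$, choose an integer $m\ge2$ such that
\begin{equation}\label{eq:m}
e^{1-m/2}\le\tfrac12(12m)^{-p},
\end{equation}
and put $K=12m$. These numbers depend only on the data.

A \emph{normal form at scale $\ell$, with parameter $\beta$}, is an expression
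\[M=H+c+\sum_x\Pi_{x,\ell}Y_x+\sum_xS_x+\widehat W,\]
where $c\in\mathbb{C}$, the sums and the interaction $W$ are finite, and:
\begin{enumerate}
\item[(N1)] $Y_x$ is silent, $|Y_x|_x\le\beta$, and
$\tail_{x,R}(Y_x)\le\beta R^{-p-1}$ for all $R\ge\ell$;
\item[(N2)] $S_x\in\cA_{B(x,\ell)}$, $\|S_x\|\le\ell^{6d-p}$ and
$\nu(S_x)\le\ell^{-p}$;
\item[(N3)] $\|W\|_{\ell,1}\le\ell^{-p}$.
\end{enumerate}
We say that it \emph{lives in} a set if that set contains every $x$ with
$Y_x\ne0$ or $S_x\ne0$, and every $X$ with $W_X\ne0$.

\begin{prop}\label{prop:step}
For every $\ell_0$ larger than a constant depending only on the data, the
following holds. Let $M$ be a normal form at scale $\ell\ge\ell_0$, with parameter
$\beta\le2/\ell_0$, living in $B(o,n)$. Then there is a finite sum $A=\sum A_x$
with
\[A_x\in\cA_{B(x,K\ell)},\qquad\|A_x\|\le C\ell^{4d-p},\]
such that $e^{-A}Me^A$ is a normal form at scale $K\ell$, with parameter
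$\beta+1/\ell$, living in $B(o,n+2K\ell)$.
\end{prop}

\begin{proof}
Put $r=3m\ell$ and $\ell'=K\ell=4r$, and write
\[D=\sum_x\Pi_{x,\ell}Y_x,\qquad Y=\sum_xY_x.\]
Constants do not depend on $\ell$ or $\ell_0$. We take $\ell_0\ge\max(\rho,2)$,
and increase it finitely many times below.

\medskip\noindent\emph{Step 1: small and large sets.}
Let $W^>$ consist of the terms of $W$ with $|X|_\ell>m$. We share the other terms
among their sites, by setting
\[O_x=S_x+\sum_{X\ni x,\ |X|_\ell\le m}\frac{W_X}{|X|}.\]
Then $\sum S_x+\widehat W=\sum O_x+\widehat{W^>}$. By Lemma \ref{lemm:cover},
$O_x\in\cA_{B(x,r)}$, and by (N2) and (N3),
\begin{equation}\label{eq:O}
\|O_x\|\le2\ell^{6d-p},\qquad\nu(O_x)\le C\ell^{-p}.
\end{equation}
For the sets of $W^>$, Lemma \ref{lemm:cover} gives
$|X|_{\ell'}\le|X|_\ell+1-m/2$. Hence by \eqref{eq:m},
\begin{equation}\label{eq:large}
\|W^>\|_{\ell',1}\le\tfrac12\ell'^{-p}.
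\end{equation}

\medskip\noindent\emph{Step 2: choice of $A$.}
Let $\bar O_x=O_x-\omega(O_x)$, so that $\bar O_x\Omega=QO_x\Omega$. By Lemma
\ref{lemm:nu}(a) and \eqref{eq:O}, the vectors $\bar O_x\Omega$ and
$\bar O_x^*\Omega$ have norm at most $C\ell^{7d/2-p}$. This is at most
$\eta:=\ell^{4d-p}$ if $\ell_0$ is large. Apply Lemma \ref{lemm:creation} to
$\bar O_x$ and to $\bar O_x^*$, with this $\eta$ and $k=p+\lceil d\rceil+1$. Call
the results $a_x$ and $b_x$, and define
\[\tilde A_x=b_x^*-a_x,\qquad A_x=\Pi_{x,2r}\tilde A_x,\qquad
U_x=\bar O_x+[H,\tilde A_x].\]
All these vanish when $O_x=0$. We have $\|A_x\|\le C\ell^{4d-p}$, and
$\tail_{x,R}(\tilde A_x)\le C\ell^{10d-p}R^{-k}$ for $R\ge2r$. By Lemma
\ref{lemm:local}(c), $U_x$ is well defined and
\begin{equation}\label{eq:tailA}
\|[H,\tilde A_x-\Pi_{x,R}\tilde A_x]\|\le C\ell^{10d-p}R^{-p-1}\qquad(R\ge2r).
\end{equation}
Since $\tilde A_x\Omega=-G^2O_x\Omega$ and
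$\tilde A_x^*\Omega=G^2O_x^*\Omega$, we find
\[U_x\Omega=QO_x\Omega+H\tilde A_x\Omega=0,\qquad
U_x^*\Omega=QO_x^*\Omega-H\tilde A_x^*\Omega=0.\]
Thus $U_x$ is silent.

\medskip\noindent\emph{Step 3: the new normal form.}
Expanding $e^{-A}Me^A$ as in Section \ref{sec:perturbation}, with balls of radius
$\ell'$, we obtain
\[e^{-A}Me^A=H+c'+\sum_x\Pi_{x,\ell'}Y'_x+\sum_xS'_x+\widehat{W'},\]
where $c'=c+\sum\omega(O_x)$, $Y'_x=Y_x+U_x$, and
\begin{align*}
S'_x&=\bar O_x+[H+D,A_x]+\Pi_{x,\ell}Y_x-\Pi_{x,\ell'}Y'_x,\\
W'&=W^>+\sum_{j\ge2}\frac{\ad^jI}{j!}+\sum_{j\ge1}\frac{\ad^jJ}{j!}.
\end{align*}
Here $I$ is the interaction which attaches $h_x+\Pi_{x,\ell}Y_x$ to $B(x,\ell)$
for each $x$, and $J$ is obtained from $W$ by attaching in addition $S_x$ to
$B(x,\ell)$. We have $A_x=Y'_x=S'_x=0$ unless $x\in B(o,n)$, and the sets
carrying $W'$ lie in $B(o,n+\ell'+2\ell)$. So the new expression is finite and
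lives in $B(o,n+2\ell')$. It remains to check the three conditions.

\medskip\noindent\emph{Step 4: condition \textup{(N1)}.}
By \eqref{eq:O}, Lemma \ref{lemm:local}(b) and \eqref{eq:tailA},
$\|U_x\|\le C\ell^{6d-p}$. For $R\ge\ell'$, the operator
$\bar O_x+[H,\Pi_{x,\lfloor R/2\rfloor}\tilde A_x]$ belongs to $\cA_{B(x,R)}$, so
\eqref{eq:tailA} gives
\begin{equation}\label{eq:tailU}
\tail_{x,R}(U_x)\le C\ell^{10d-p}R^{-p-1}\le\ell^{-1}R^{-p-1}.
\end{equation}
Using $\tail_{x,R}(U_x)\le2\|U_x\|$ for $R<\ell'$, we deduce
\[|U_x|_x\le C\ell^{q+6d-p}+C\ell^{10d-p}\le\ell^{-1}.\]
Hence $Y'_x$ satisfies (N1) at scale $\ell'$ with parameter $\beta+1/\ell$.

\medskip\noindent\emph{Step 5: condition \textup{(N2)}.}
We have $S'_x\in\cA_{B(x,\ell')}$, because $2r+2\ell\le\ell'$. Moreover
$S'_x=[D,A_x]+F_x$, where
\[F_x=(U_x-\Pi_{x,\ell'}U_x)-[H,\tilde A_x-A_x]
+(\Pi_{x,\ell}Y_x-\Pi_{x,\ell'}Y_x).\]
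By \eqref{eq:tailU}, \eqref{eq:tailA} and (N1), $\|F_x\|\le C\ell^{-p-1}$. At most
$C\ell^d$ terms of $D$ meet the support of $A_x$, each of norm at most $1$. So,
for $\ell_0$ large,
\[\|S'_x\|\le C\ell^{5d-p}\le\ell'^{\,6d-p}.\]

To bound $\nu(S'_x)$ we first replace $D$ by the silent operator $Y$. For every
$y$, (N1) gives
\[\|[Y_y-\Pi_{y,\ell}Y_y,A_x]\|\le2\|A_x\|\ell^{-p-1}.\]
If $\dist(x,y)>4r$, put $R=\lfloor\dist(x,y)/2\rfloor\ge\ell$. Then $A_x$
commutes with $\cA_{B(y,R)}$, and the same commutator has norm at most
$2\|A_x\|R^{-p-1}$. Summing over $y$ by dyadic shells,
\[\|[Y-D,A_x]\|\le C\ell^{d-p-1}\|A_x\|\le C\ell^{-p-1}.\]
Next, $[H,A_x]=U_x-\bar O_x-[H,\tilde A_x-A_x]$ and $\nu(U_x)=0$. Hence
$\nu([H,A_x])\le C\ell^{-p}$ by \eqref{eq:O} and \eqref{eq:tailA}. Lemma
\ref{lemm:nu}(b) now yields
\[\nu(S'_x)\le\nu([Y,A_x])+C\ell^{-p-1}\le C(\beta+\ell^{-1})\ell^{-p}
\le\frac{3C}{\ell_0}\,\ell^{-p}.\]
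This is at most $\ell'^{-p}=K^{-p}\ell^{-p}$ if $\ell_0$ is large.

\medskip\noindent\emph{Step 6: condition \textup{(N3)}.}
By Lemma \ref{lemm:cover}, $\|I\|_{\ell',2}\le C\ell^d$ and
$\|J\|_{\ell',2}\le C\ell^{7d-p}$. Lemma \ref{lemm:conj} applies at scale
$\ell'$, with ratio
\begin{equation}\label{eq:theta}
\theta=C\ell'^{\,2d}\sup_x\|A_x\|\le C\ell^{6d-p}\le\tfrac12.
\end{equation}
The two series in $W'$ therefore have total $\|\cdot\|_{\ell',1}$ norm at most
\[C\ell^d\theta^2+C\ell^{7d-p}\theta\le C\ell^{13d-2p}\le\tfrac12\ell'^{-p}\]
for $\ell_0$ large, since $p\ge13d+1$. Together with \eqref{eq:large} this gives
(N3).
\end{proof}

\begin{rema}\label{rema:symmetry}
Once $w$ and $f$ are fixed, the construction involves no choice. If $\Gamma$ is a
torus, and $\omega$, the terms $h_x$ and the given normal form are translation
invariant, then so is the new normal form. In that case Assumption
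\ref{hypo:stable} is used, here and in the next section, only for families of
translates of a single operator.
\end{rema}

\section{Stability of the gap}\label{sec:gap}

Fix $\ell_0\ge16\Theta$ as in Proposition \ref{prop:step}, to be increased once
more in Section \ref{sec:analytic}. Set $\ell_j=K^j\ell_0$ and
$\varepsilon_0=\ell_0^{-p}$.

\subsection{Location of the spectrum}

Let $V$ be finite with $\|V\|_*<\varepsilon_0$. Then $H+\widehat V$ is a normal
form at scale $\ell_0$, with parameter $0$ and $W=V$, living in some ball
$B(o,n)$. Since $\sum_j1/\ell_j\le2/\ell_0$, Proposition \ref{prop:step} can be
applied indefinitely. It provides invertible local operators $T_j$, products of
the successive $e^A$, such that $T_j^{-1}(H+\widehat V)T_j$ is a normal form at
scale $\ell_j$, with parameter at most $2/\ell_0$, living in $B(o,n+4\ell_j)$.

Let $Y^{(j)}$ be the sum of its silent operators $Y_x$, and $c_j$ its constant.
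Then
\[T_j^{-1}(H+\widehat V)T_j=c_j+M_j+Z_j,\qquad M_j=H+Y^{(j)},\]
where by (N1)--(N3) and $p>7d$,
\[\zeta_j:=\|Z_j\|\le3\kappa(n+4\ell_j)^d\,\ell_j^{6d-p}\longrightarrow0.\]

The operator $M_j$ vanishes on $\Omega$ and preserves $\Omega^\perp$. By Lemma
\ref{lemm:nu}(b), $\|GY^{(j)}G\|\le4\Theta/\ell_0\le1/4$. So for
$\phi\perp\Omega$ in the domain of $H$,
\[\re\langle\phi,M_j\phi\rangle\ge\tfrac34\langle\phi,H\phi\rangle
\ge\tfrac34\gamma\|\phi\|^2,\]
and the same holds for $M_j^*$. Consequently, for $z\ne0$ with
$\re z<3\gamma/4$,
\begin{equation}\label{eq:resolvent}
\|(M_j-z)^{-1}\|\le\max\Big\{\frac1{|z|},\frac1{3\gamma/4-\re z}\Big\}.
\end{equation}

Take $j$ so large that $\zeta_j<\gamma/8$. By \eqref{eq:resolvent} and a Neumann
series, for every $s\in[0,1]$ the spectrum of $M_j+sZ_j$ lies in
\[\{|z|\le\zeta_j\}\cup\{\re z\ge3\gamma/4-\zeta_j\}.\]
The Riesz projection of $M_j+sZ_j$ for the circle $|z|=\gamma/4$ is continuous in
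$s$, and equals $1-Q$ at $s=0$. Its value $P_j$ at $s=1$ thus has rank one. Hence
$M_j+Z_j$ has one algebraically simple eigenvalue in the disc, and the rest of
its spectrum has real part larger by at least
$3\gamma/4-2\zeta_j\ge\gamma/2$. As $T_j$ and $T_j^{-1}$ preserve the domain of
$H$, this proves Theorem \ref{theo:A}.

For later use, note that $P_V=T_jP_jT_j^{-1}$, and that $P_j\to1-Q$ in norm by
\eqref{eq:resolvent} and the resolvent identity.

\subsection{Analyticity}\label{sec:analytic}

The spectrum of $H+\widehat V$ lies within distance $\|\widehat V\|$ of
$[0,\infty)$. Its part in any left half-plane is therefore confined to a compact
set, locally uniformly in $V$. By ordinary perturbation theory
\cite[Chapters IV and VII]{Kato}, near a given $V$ the eigenvalue $E(V)$ and its
projection continue holomorphically, and the continued eigenvalue remains the
point of the spectrum with smallest real part. So it coincides with $E$, and $E$
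and $\omega_V(O)$ are holomorphic.

Let $V\neq0$ and $R=\varepsilon_0/\|V\|_*$. The function $g(z)=-E(zV)$ is
holomorphic for $|z|<R$, vanishes at $0$, and satisfies
$\re g\le R\|\widehat V\|$. By Carath\'eodory's inequality, its $n$-th Taylor
coefficient is at most $2R\|\widehat V\|R^{-n}$ in modulus. This is the announced
bound on $E_n$. Summing it gives
\begin{equation}\label{eq:Ebound}
|E(V)|\le4\|\widehat V\|\qquad\text{when }\|V\|_*\le\varepsilon_0/2.
\end{equation}

Finally let $O\in\cA_X$ with $X$ connected, and view it as an interaction
$O^{(0)}$ with one term. Expanding the successive conjugations expresses
$T_j^{-1}OT_j$ as the sum of the terms of an interaction $O^{(j)}$. By Lemmas
\ref{lemm:cover} and \ref{lemm:conj} and by \eqref{eq:theta},
\[\|O^{(j+1)}\|_{\ell_{j+1},1}\le
\big(1+C\ell_j^{6d-p}\big)\|O^{(j)}\|_{\ell_j,1}.\]
For $\ell_0$ large, the product of all these factors is at most $2$. Every set
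carrying $O^{(j)}$ contains $X$, so
\[\|T_j^{-1}OT_j\|\le\|O^{(j)}\|_{\ell_j,1}\le2e^{|X|}\|O\|.\]
As $P_j$ has rank one,
\[|\omega_V(O)|=|\tr(P_jT_j^{-1}OT_j)|\le2e^{|X|}\|O\|\,\|P_j\|.\]
Letting $j\to\infty$ completes the proof of Theorem \ref{theo:B}.

\section{The thermodynamic limit}\label{sec:limit}

We now prove Theorem \ref{theo:C}. We use the following form of Vitali's theorem:
if a bounded sequence of holomorphic functions on a polydisc centered at $0$
converges at the real points, then it converges locally uniformly to a
holomorphic function.

\subsection{Infinite volume}

Assume (i). For a cube $\Lambda$, let $V_\Lambda(z)$ attach $h_x(z)-h_x(0)$ to
$B(x,\rho)$ whenever $B(x,\rho)\subset\Lambda$. On a small polydisc which does not
depend on $\Lambda$, we have $\|V_\Lambda(z)\|_*\le\varepsilon_0/2$. By Theorem
\ref{theo:B} and \eqref{eq:Ebound}, the functions $E(V_\Lambda(z))/|\Lambda|$ are
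holomorphic and uniformly bounded there.

Let $H'$ be $H$ minus all the $h_x(0)$ with $B(x,\rho)\cap\Lambda\ne\emptyset$. It
commutes with the matrix algebra $\cA_\Lambda$. The Hilbert space is thus a tensor
product, with $\cA_\Lambda$ acting on one factor and $H'$ on the other. The
operator $H+\widehat V_\Lambda(z)$ differs from $H_\Lambda(z)+H'$ by boundary
terms of norm $o(|\Lambda|)$. Hence for real $z$,
\[E(V_\Lambda(z))=\min\operatorname{spec}H_\Lambda(z)
+\inf\operatorname{spec}H'+o(|\Lambda|).\]
Subtracting the same identity at $z=0$, where the left-hand side vanishes, we get
\[\frac{E(V_\Lambda(z))}{|\Lambda|}\longrightarrow e(z)-e(0).\]
By Vitali's theorem, $e$ is real analytic near $0$.

For each local $O$, the functions $\omega_{V_\Lambda(z)}(O)$ are holomorphic and
uniformly bounded by Theorem \ref{theo:B}. By Montel's theorem and a diagonal
argument, along a sequence of cubes exhausting $\mathbb{Z}^d$ they converge, for
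all local $O$, to holomorphic functions $\omega_z(O)$, with $\omega_0=\omega$. For
real $z$, $\omega_z$ is a limit of states, and the inequality
\[\omega_{V_\Lambda(z)}\big(O^*[H+\widehat V_\Lambda(z),O]\big)\ge0\]
passes to the limit, because the commutator equals $\sum_x[h_x(z),O]$ for large
$\Lambda$. This says that $\omega_z$ is a ground state of the terms $h_x(z)$.

\subsection{Periodic boundary conditions}

Assume (ii); we may suppose $\varepsilon_*\le1$. On each large torus the ground
state is unique, hence translation invariant, and Assumption \ref{hypo:gap}
holds. The proof of Proposition \ref{prop:stable} gives Assumption
\ref{hypo:stable} for families of translates, with $\Theta=1/\varepsilon_*$. By
Remark \ref{rema:symmetry}, Theorems \ref{theo:A} and \ref{theo:B} hold for
translation invariant $V$, with $\varepsilon_0$ independent of $L$.

Let $V_L(z)$ have terms $h_x(z)-h_x(0)$, for all $x$ in the torus. As before, the
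functions $E(V_L(z))/L^d$ are holomorphic and uniformly bounded on a fixed
polydisc. For real $z$ they converge to $e(z)-e(0)$, since the periodic and free
Hamiltonians differ by $O(L^{d-1})$ in norm. Vitali's theorem ends the proof of
Theorem \ref{theo:C}.

\end{document}
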